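\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bT}{\mathbf T}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill{\bf Q.E.D.}\par\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Horn's problem for tetrahedra is undecidable}
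\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Thompson's conjecture, polygons in a symmetric space of non-compact type
and polygons in its tangent space have the same vector-valued side lengths,
and these form a polyhedral cone. This extends to a graph exactly when the
graph has no tetrahedron as a minor. We prove that the tetrahedron is
universal: the unitary representations of any finitely presented
$*$--algebra are the tetrahedra with six suitable spectra. Consequently the
tetrahedral Horn problem, additive or multiplicative, is complete for the
existential theory of the reals, is undecidable up to multiplicity, and
detects the failure of Connes' embedding conjecture.
\end{abstract}

\section{Introduction}
\label{sec_intro}

Horn's problem asks for the possible spectra of Hermitian matrices $A$, $B$
and $A+B$. The work of Klyachko \cite{Kl1} and of Knutson and Tao \cite{KT}
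answers it by a recursively generated list of linear inequalities.
Thompson's conjecture says that the logarithms of the singular values of
$g$, $h$ and $gh$ obey the same constraints. It was proved for $GL(n,\C)$ in
\cite{Kl2}, for quasi-split groups in \cite{AMW}, and for all real
semi-simple groups by Kapovich, Leeb and Millson \cite{KLM} and by Evens and
Lu \cite{EL}. Horn's inequalities even hold in every finite von Neumann
factor \cite{BCDLT}. All these results concern the side lengths of triangles
and polygons.

The next figure is the tetrahedron. Here one prescribes the spectra of
\begin{equation}
\label{eq_six}
A,\quad B,\quad C,\quad A+B,\quad B+C,\quad A+B+C,
\end{equation}
or the singular values of the six corresponding products. The additive
problem was considered by Christandl, \c{S}ahino\u{g}lu and Walter
\cite{CSW}. Alekseev, Christandl and Fraser \cite{ACF} relate it to the
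asymptotics of $6j$--symbols and give, for each matrix size, an infinite
hierarchy of inequalities. Alekseev, Berenstein, Gurenkova and Li
\cite{ABGL} study the multiplicative problem and its tropical limit.

In this paper we show that neither problem has a solution of the kind found
for triangles. Our main result, Theorem \ref{thm_main}, attaches to any
finite system of polynomial relations among unitaries six spectra whose
tetrahedra are exactly the solutions of the system, in every dimension at
once and in every finite von Neumann algebra. It has the following
consequences, in the additive and in the multiplicative setting.
\begin{itemize}
\item Deciding whether six characteristic polynomials come from a
tetrahedron is as hard as solving arbitrary real polynomial systems.
\item No algorithm decides whether they do so after all multiplicities are
multiplied by some positive integer.
\item No recursively enumerable list of effectively checkable inequalities
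describes the limits of the spectra of tetrahedra.
\item There is a tetrahedron in a ${\rm II}_1$ factor whose six spectra
cannot be approximated by those of any tetrahedra of matrices.
\end{itemize}
The last three statements also use the theorem ${\rm MIP}^*={\rm RE}$ of Ji,
Natarajan, Vidick, Wright and Yuen \cite{JNVWY}.

The closest earlier result known to us is due to Collins and Dykema
\cite{CD}. They reformulated Connes' embedding problem as a question on the
spectrum of $a_1\otimes x_1+a_2\otimes x_2$, where $a_1,a_2$ are arbitrary
Hermitian matrix coefficients. Our result shows that the six plain sums
(\ref{eq_six}) already suffice. In spirit it follows the universality
theorems of Kapovich and Millson for linkages \cite{KM}, but the graph is now
fixed and has four vertices. It is well known that linear relations among
projections can encode complicated algebras \cite{OS,Fr}, and Lemma
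\ref{lem_frame} is a version of the classical coordinatization by frames.
The new step is to force an arbitrary system of such relations by six
spectra.

Section \ref{sec_problem} determines the graphs for which Thompson's
conjecture holds, states Theorem \ref{thm_main}, and derives its corollaries.
Section \ref{sec_flows} turns relations among unitaries into flows of
projections on a graph, and Section \ref{sec_proof} turns these flows into
tetrahedra. The Appendix puts the theorem of \cite{JNVWY} in the form that we
need.

\section{Thompson's conjecture and the tetrahedral problem}
\label{sec_problem}

\subsection{Thompson's conjecture for graphs}

Let $G_0$ be a connected non-compact semi-simple Lie group with finite center
and Cartan decomposition $\fg_0=\fk_0+\fp_0$. Put $X_0=G_0/K_0$, with base
point $\ast$, and let $\fa_0^+\subset\fa_0\subset\fp_0$ be a closed Weyl
chamber. An ordered pair of points of $X_0$ has {\it length}
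$\lambda\in\fa_0^+$ if $G_0$ moves it to $(\ast,\exp\lambda\cdot\ast)$. An
ordered pair of points of $\fp_0$ has length $\lambda$ if $K_0\ltimes\fp_0$
moves it to $(0,\lambda)$. In both cases the two points are at distance
$|\lambda|$, and reversing the pair acts linearly on $\lambda$.

Let $\Gamma$ be a finite simple graph with oriented edges. A map from its
vertices to $X_0$ assigns a length to every edge. Denote by $\cL(\Gamma,X_0)$
the set of all tuples of lengths so obtained, and define $\cL(\Gamma,\fp_0)$
in the same way. For a cycle $\Gamma$ the two sets coincide and form a convex
polyhedral cone \cite{KLM,EL}. We write $\Delta$ for the complete graph on
four vertices.

\begin{prop}
\label{prop_graphs}
If $\Delta$ is not a minor of $\Gamma$, then
$\cL(\Gamma,X_0)=\cL(\Gamma,\fp_0)$, and this set is a convex polyhedral
cone. If $\Delta$ is a minor of $\Gamma$, then
$\cL(\Gamma,X_0)\neq\cL(\Gamma,\fp_0)$, and $\cL(\Gamma,\fp_0)$ is not
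convex.
\end{prop}

\pf A graph without a $\Delta$ minor is a subgraph of a graph $\Gamma'$ built
from triangles by repeatedly attaching a new triangle along an edge
\cite[\S7.3]{Di}. Since the relevant group is transitive on pairs of a given
length, a tuple of lengths on $\Gamma'$ is realized if and only if it is
realized on each triangle. The first assertion thus holds for $\Gamma'$, and
it passes to $\Gamma$ by projection.

Suppose that $\Delta$ is a minor. Some component of $\Gamma$ can then be
partitioned into four connected parts, any two of which are joined by an
edge. Give length $0$ to the edges inside the parts and in the other
components, and give the same length to all edges leading from one given part
to another. This exhibits the sets for $\Delta$ as one and the same linear
slice of the sets for $\Gamma$. So we may take $\Gamma=\Delta$.

Fix $0\neq\lambda\in\fa_0^+$ and consider the points $0,\lambda,-\lambda,\eta$
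of $\fp_0$, with $\eta\in K_0\cdot\lambda$. As $\eta$ varies, four lengths
stay fixed and $\langle\lambda,\eta\rangle$ fills a non-trivial interval. The
other two lengths $\mu_+,\mu_-$ lie on the sphere
$|\mu_+|^2+|\mu_-|^2=4|\lambda|^2$. By the parallelogram law the whole slice
of $\cL(\Delta,\fp_0)$ with these four fixed lengths lies on that sphere, so
it is not convex.

Suppose that the six lengths are realized in $X_0$. One point is then the
midpoint of two others, so we may take the points to be $\ast$,
$\exp(\pm\xi)\cdot\ast$ and $\exp\eta'\cdot\ast$, with
$\xi,\eta'\in K_0\cdot\lambda$. The exponential map does not decrease
distances, so $|\mu_\pm|\geq|\eta'\mp\xi|$. Adding the squares shows that
both are equalities. Hence $\langle\xi,\eta'\rangle=\langle\lambda,\eta\rangle$,
and the flat triangle lemma \cite[II.2.9]{BH} gives $[\xi,\eta']=0$. Thus
$\xi,\eta'$ are simultaneously conjugate into $\fa_0$, which leaves only
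finitely many values for $\langle\lambda,\eta\rangle$. \qed

The linear slice in this proof also shows that the problem for any graph with
a $\Delta$ minor contains the problem for $\Delta$. We now study the latter
for the groups $GL(n,\F)$, where $\F$ is $\R$, $\C$ or $\mathbb H$.

\subsection{Tetrahedra and the main theorem}

\begin{nota}
\label{nota_main}
{\em
A {\it tracial algebra} $(M,\tau)$ is either a matrix algebra $M_d(\F)$ with
$\tau=\frac1d{\rm Re\,tr}$, or a von Neumann algebra with a faithful normal
tracial state. Non-zero corners $eMe$ and matrix algebras $M_n(M)$ carry
their normalized traces.

We treat two cases together. In the {\it additive case} a point is a
self-adjoint element of $M$, and the origin is $0$. In the {\it
multiplicative case} a point is a positive invertible element, and the origin
is $1$. For points $P,P'$ set, respectively,
\[
\delta(P,P')=P'-P,\qquad\qquad \delta(P,P')=P^{-1/2}P'P^{-1/2}.
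\]
For matrices the points form the spaces $\fp_0$ and $X_0$ of the general
linear group, and prescribing the length of $(P,P')$ amounts to prescribing
the eigenvalues of $\delta(P,P')$.

Let $\chi$ be a monic polynomial of degree $n$ with real roots. A
self-adjoint element has {\it type} $\chi$ if its spectrum is the set of
roots of $\chi$, and the spectral projection of each root of multiplicity
$\mu$ has trace $\mu/n$. In $M_{nd}(\C)$ this says that the characteristic
polynomial is $\chi^d$.
}
\end{nota}

\begin{dfn}
{\em
A {\it datum} of degree $n$ is a tuple
\[
\Lambda=(\chi_X,\chi_Y,\chi_Z,\chi_{XY},\chi_{ZX},\chi_{ZY})
\]
of monic polynomials of degree $n$ with rational coefficients and real roots
(positive roots in the multiplicative case). A {\it $\Lambda$--tetrahedron}
in $M$ is a triple of points $(X,Y,Z)$ such that
\[
X,\quad Y,\quad Z,\quad \delta(X,Y),\quad \delta(Z,X),\quad \delta(Z,Y)
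\]
have these six types. The fourth vertex is the origin. We denote by
$\cM_d(\Lambda)$ the space of $\Lambda$--tetrahedra in $M_{nd}(\F)$ modulo
unitary conjugation.
}
\end{dfn}

In the additive case, $A=Z$, $B=X-Z$, $C=Y-X$ gives the six matrices
(\ref{eq_six}). In the multiplicative case, write $Z=g_1g_1^*$,
$X=g_1g_2(g_1g_2)^*$ and $Y=g_1g_2g_3(g_1g_2g_3)^*$. Then $\Lambda$
prescribes the squared singular values of $g_1$, $g_2$, $g_3$, $g_1g_2$,
$g_2g_3$ and $g_1g_2g_3$.

\begin{dfn}
{\em
A {\it unitary presentation} $\cA$ consists of finitely many letters $u_k$
and finitely many non-commutative polynomials in the $u_k$ and $u_k^*$ with
rational coefficients. A {\it representation} of $\cA$ in a tracial algebra
$N$ is a tuple of unitaries of $N$ on which these polynomials vanish. We
denote by $\Rep_d(\cA)$ the space of representations in $M_d(\F)$ modulo
unitary conjugation.
}
\end{dfn}

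\begin{thm}
\label{thm_main}
In either case, one can compute from a unitary presentation $\cA$, in
polynomial time, a datum $\Lambda$ of some degree $n$ with the following
properties.

1) Every representation $\rho$ of $\cA$ in a tracial algebra $N$ determines a
$\Lambda$--tetrahedron $\bT(\rho)$ in $M_n(N)$.

2) Every $\Lambda$--tetrahedron in a tracial algebra $M$ has this form. That
is, there are a projection $e\in M$, a trace-preserving $*$--isomorphism
$M\cong M_n(eMe)$, and a representation $\rho$ of $\cA$ in $eMe$ such that
the tetrahedron is $\bT(\rho)$.

3) For every $d\geq1$ and every $\F$, the map $\bT$ induces a homeomorphism
\[
\Rep_d(\cA)\ \cong\ \cM_d(\Lambda).
\]
\end{thm}

For instance, for every finitely presented group $\pi$ there is a single
datum $\Lambda$ with $\cM_d(\Lambda)\cong{\rm Hom}(\pi,U(d))/U(d)$ for all
$d$, when $\F=\C$.

\subsection{Consequences}

Recall that $\exists\R$ is the class of problems reducible in polynomial time
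to the solvability of a system of real polynomial equations with rational
coefficients. It contains NP.

\begin{cor}
\label{cor_exact}
In either case the following statements hold.

1) For each $\F$, deciding whether $\cM_1(\Lambda)$ is non-empty is
$\exists\R$--complete.

2) For each $\F$, no algorithm decides whether $\cM_d(\Lambda)$ is non-empty
for some $d$. In particular, the least such $d$ is not bounded by any
computable function of $\Lambda$.

3) For $\F=\C$ and every compact real algebraic set $S$ defined over $\Q$,
some $\cM_1(\Lambda)$ is homeomorphic to a finite non-empty disjoint union of
copies of $S$.
\end{cor}

\pf 1) The problem lies in $\exists\R$, because the type of a matrix is
determined by the traces of its powers. By \cite{AAM}, it is
$\exists\R$--hard to decide whether a system of equations $x_i=1$,
$x_i+x_j=x_k$, $x_ix_j=1$ has a solution with all $x_i\in[\frac12,2]$. Given
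such a system, let $\cA$ have commuting letters $u_i$, subject to the given
equations with $x_i=\frac54+\frac38(u_i+u_i^*)$. A solution gives a
representation by rotations in $M_2(\R)\subset M_2(\F)$. Conversely, in a
representation the $x_i$ are commuting Hermitian matrices, and a joint
eigenvalue is a solution. So the system is solvable if and only if
$\cM_2(\Lambda)\neq\emptyset$. This space is $\cM_1$ for the datum obtained
by squaring the six polynomials.

2) Apply Theorem \ref{thm_main} to the presentations $\cA_T$ of Theorem
\ref{thm_games}. The existence of a finite-dimensional representation does
not depend on $\F$. Hence some $\cM_d(\Lambda)$ is non-empty if and only if
the Turing machine $T$ halts. For each fixed $d$ the question is decidable by
Tarski's theorem, which gives the last sentence.

3) Rescale so that $S\subset(-1,1)^r$, and substitute
$x_i=\frac12(u_i+u_i^*)$ in the equations of $S$. Then
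$\Rep_1(\cA)\subset U(1)^r$ consists of $2^r$ copies of $S$. \qed

For triangles, multiplying all multiplicities by $d$ does not affect
solvability \cite{KT}. Part 2) shows that nothing of this survives for
tetrahedra. One might hope that the problem becomes tame again in the limit.

Call $\Lambda$ {\it approximable} if there is a sequence of triples of points
in complex matrix algebras, of arbitrary sizes, whose six normalized
eigenvalue distributions converge weakly to those prescribed by $\Lambda$. We
require the points to be uniformly bounded, together with their inverses in
the multiplicative case. Equivalently, there is a $\Lambda$--tetrahedron in a
tracial ultraproduct of complex matrix algebras.

\begin{cor}
\label{cor_limit}
In either case the following statements hold.

1) The set of data that are not approximable is not recursively enumerable.

2) There are a datum $\Lambda$ that is not approximable and a
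$\Lambda$--tetrahedron in a ${\rm II}_1$ factor.

3) There is an approximable datum $\Lambda$ with $\cM_d(\Lambda)=\emptyset$
for all $d$.
\end{cor}

\pf Non-zero corners of a tracial ultraproduct of matrix algebras, and matrix
algebras over it, are again such ultraproducts. By Theorem \ref{thm_main},
the datum of $\cA$ is therefore approximable if and only if $\cA$ has a
representation in such an ultraproduct.

1) By Theorem \ref{thm_games}, the datum of $\cA_T$ is not approximable if
and only if $T$ does not halt.

2) By Corollary \ref{cor_gap}, some presentation has a representation in a
tracial von Neumann algebra $N$ but none in an ultraproduct of matrix
algebras. Its datum is not approximable and has a tetrahedron in $M_n(N)$.
Every tracial von Neumann algebra embeds in a ${\rm II}_1$ factor with
preservation of the trace.

3) Take letters $u,v,z$ with $zu=uz$, $zv=vz$, $uv=zvu$ and $5(z+z^*)=6$. The
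possible eigenvalues $(3\pm4\sqrt{-1})/5$ of $z$ are not roots of unity.
Taking determinants on an eigenspace of $z$ excludes finite-dimensional
representations. Clock and shift matrices give a representation in an
ultraproduct. \qed

\begin{rem}
{\em
Suppose that the approximable data were cut out by a recursively enumerable
list of inequalities, such that a violation of any one of them can be
verified in finite time. Searching through the list would enumerate the
non-approximable data, contrary to Corollary \ref{cor_limit}. Horn's
inequalities form such a list for triangles. There is no conflict with
\cite{ACF}, whose inequalities depend on the matrix size. Part 2) of the
corollary shows that the theorem of \cite{BCDLT} fails as soon as one passes
from two summands to the six sums (\ref{eq_six}).
}
\end{rem}

\begin{rem}
{\em
In our construction four of the six spectra consist of rational numbers. The
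other two contain real algebraic numbers, which is why data are given by
polynomials. We do not know whether Theorem \ref{thm_main} holds with all
eigenvalues rational.
}
\end{rem}

\section{Linear relations and flows of projections}
\label{sec_flows}

We first simplify the presentation $\cA$. Add a letter $u_0$ standing for
$1$, a letter for each $u_k^*$, and a letter for each initial segment of each
monomial in the relations. This takes polynomial time and does not change the
representations. We may therefore assume that the letters are
$u_0=1,u_1,\dots,u_r$, and that every relation is either a {\it product
relation} $u_ku_l=u_m$ or a {\it linear relation} $\sum_kc_ku_k=0$, with
$c_k\in\Q$ not all zero. Let $\mathcal T$ be the set of triples $(k,l,m)$ of
the product relations, together with all triples $(k,0,k)$ and $(0,k,k)$.

Introduce unknown projections
\[
e_1,\ e_2,\ e_3,\qquad p_k^{ij},\ q_k^{ij}\quad(1\leq i<j\leq3,\ 0\leq k\leq r),
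\qquad t_{klm}\quad((k,l,m)\in\mathcal T),
\]
subject to the equations
\begin{align}
e_1+e_2+e_3&=1, \label{eq_a}\\
4p_k^{ij}+5q_k^{ij}-6e_i-3e_j&=0, \label{eq_b}\\
2p_k^{12}+2p_l^{23}+2p_m^{13}-3t_{klm}&=1, \label{eq_c}\\
\textstyle\sum_kc_k\,(2p_k^{12}-e_1-e_2)&=0, \label{eq_d}
\end{align}
with one equation (\ref{eq_d}) for each linear relation.

A representation $\rho=(u_k)$ in $N$ gives a solution in $M_3(N)$, which we
call {\it standard}. The $e_i$ are the diagonal matrix units. In rows and
columns $i,j$ we put
\[
p_k^{ij}=\frac12\begin{pmatrix}1&u_k\\u_k^*&1\end{pmatrix},\qquad
q_k^{ij}=\frac15\begin{pmatrix}4&-2u_k\\-2u_k^*&1\end{pmatrix},
\]
with zeros elsewhere. Finally $t_{klm}=\frac13\xi\xi^*$, where $\xi$ is the
column with entries $1,u_k^*,u_m^*$. All these projections have trace
$\frac13$.

\begin{lem}
\label{lem_frame}
Given any solution of (\ref{eq_a})--(\ref{eq_d}) by projections in a tracial
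algebra $N'$, there is a trace-preserving $*$--isomorphism
$N'\cong M_3(e_1N'e_1)$ under which it is the standard solution of a
representation of $\cA$.
\end{lem}

\pf By (\ref{eq_a}) the $e_i$ are mutually orthogonal. Fix $i,j,k$, let $h$
be the remaining element of $\{1,2,3\}$, and write $p=p_k^{ij}$ and
$D=6e_i+3e_j$. Since $(D-4p)/5$ is a projection,
\[
4(Dp+pD)-36p=D^2-5D=6e_i-6e_j .
\]
Compressing by $e_i$, $e_j$ and $e_h$ gives $e_ipe_i=\frac12e_i$,
$e_jpe_j=\frac12e_j$ and $e_hpe_h=0$. The last equality implies $pe_h=0$.
Hence $2p=e_i+e_j+u+u^*$ with $u=2e_ipe_j$, and $p^2=p$ gives $uu^*=e_i$ and
$u^*u=e_j$. Denote this partial isometry by $u_k^{ij}$.

By (\ref{eq_c}), the element $3t_{klm}$ is the sum of $1$, of
$u_k^{12}+u_l^{23}+u_m^{13}$, and of the adjoint of the latter. The $(1,3)$
entry of the identity $(3t_{klm})^2=3(3t_{klm})$ reads
\begin{equation}
\label{eq_product}
u_k^{12}u_l^{23}=u_m^{13}.
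\end{equation}
Use $u_0^{12}$ and $u_0^{13}$ as matrix units to identify $N'$ with
$M_3(e_1N'e_1)$. By (\ref{eq_product}) for $(0,0,0)$, the element $u_0^{23}$
is also a matrix unit. The triples $(k,0,k)$ and $(0,k,k)$ show that
$u_k^{12}$, $u_k^{23}$ and $u_k^{13}$ have the same non-zero entry, a unitary
$u_k$. The other triples give the product relations, and (\ref{eq_d}) gives
the linear relations. The $q_k^{ij}$ and $t_{klm}$ are determined by
(\ref{eq_b}) and (\ref{eq_c}). \qed

List the unknown projections as $\pi_1,\pi_2,\dots$. After collecting terms,
each equation $R$ among (\ref{eq_a})--(\ref{eq_d}) has the form
\begin{equation}
\label{eq_linear}
\sum_jc_{Rj}\left(\pi_j-\tfrac13\right)=0,\qquad c_{Rj}\in\Q .
\end{equation}
Every unknown occurs in some equation. Every equation other than
(\ref{eq_a}) has coefficients of both signs.

We now define a directed graph with positive weights on its edges. It has two
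vertices $j^+,j^-$ for each unknown, and two vertices $R^+,R^-$ for each
equation. Its edges are:
\begin{itemize}
\item $j^-\to j^+$, of weight $\sum_R|c_{Rj}|$, for each $j$;
\item $j^+\to R^{\epsilon}$ and $R^{-\epsilon}\to j^-$, both of weight
$|c_{Rj}|$, whenever $c_{Rj}$ is non-zero with sign $\epsilon$.
\end{itemize}

\begin{nota}
{\em
From now on we number the edges by $a=1,\dots,m$ and the vertices by
$b=1,\dots,k$. The edge $a$ has tail $t(a)$ and head $h(a)\neq t(a)$. Its
weight is $v_a$, rescaled so that $\sum_av_a=1$. Set
\begin{equation}
\label{eq_wm}
w_b=\frac13\sum_{h(a)=b}v_a+\frac23\sum_{t(a)=b}v_a,\qquad
m_b=\frac13\sum_{h(a)=b}1+\frac23\sum_{t(a)=b}1 .
\end{equation}
Then $\sum_bw_b=1$ and $\sum_bm_b=m$. Every vertex has either edges in both
directions or three edges, so $m_b\geq1$ and $w_b>0$.
}
\end{nota}

A {\it flow} in a tracial algebra $N'$ is a family of projections
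$p_1,\dots,p_m$ of trace $\frac13$ such that, for every vertex $b$,
\begin{equation}
\label{eq_flow}
\sum_{h(a)=b}v_ap_a+\sum_{t(a)=b}v_a(1-p_a)=w_b\cdot1 .
\end{equation}

\begin{lem}
\label{lem_flow}
Flows in $N'$ correspond bijectively to solutions of
(\ref{eq_a})--(\ref{eq_d}) by projections in $N'$. The flow of a solution
places $\pi_j$ on every edge that meets $j^+$ or $j^-$.
\end{lem}

\pf Equation (\ref{eq_flow}) is the conservation law
\[
\sum_{h(a)=b}v_a\left(p_a-\tfrac13\right)=\sum_{t(a)=b}v_a\left(p_a-\tfrac13\right).
\]
Given a flow, let $\pi_j$ be the projection on the edge $j^-\to j^+$. The law
at $j^+$ writes $\pi_j$ as a convex combination, with positive coefficients,
of the projections on the edges leaving $j^+$. Projections are extreme points
of $\{x:0\leq x\leq1\}$, so these projections all equal $\pi_j$. The same
argument applies to the edges entering $j^-$. The law at either of $R^+$ and
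$R^-$ is now (\ref{eq_linear}). Conversely, the projections of a solution
have trace $\frac13$ by Lemma \ref{lem_frame}, and the stated family
satisfies the law at every vertex. \qed

\section{The proof of Theorem \ref{thm_main}}
\label{sec_proof}

Each of the three faces at the origin has a separate task. The face
containing $X$ and $Y$ forces them to commute, so that $Y$ cuts each
eigenspace of $X$ into two pieces. The face containing $Z$ and $X$ identifies
the eigenspaces of $X$ with one another. The face containing $Z$ and $Y$ then
imposes (\ref{eq_flow}).

\subsection{The faces that contain $Z$}

The vertex $Z$ will be given by a projection $E$. Put
\[
Z=E,\ \ \kappa(s)=1\quad\mbox{(additive case)},\qquad
Z=1+E,\ \ \kappa(s)=s\quad\mbox{(multiplicative case)}.
\]
For any point $T$ and any $s\in\R$, the element $\delta(Z,T)-s$ equals
\begin{equation}
\label{eq_pencil}
T-s-\kappa(s)E
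\end{equation}
in the additive case. In the multiplicative case it is obtained from
(\ref{eq_pencil}) by multiplying on both sides by $Z^{-1/2}$. In both cases
the kernel projections of $\delta(Z,T)-s$ and of (\ref{eq_pencil}) have the
same trace.

Let $0<t_1<\dots<t_l$, and let $c_1,\dots,c_l$ be positive numbers with sum
$1$. The equation
\begin{equation}
\label{eq_secular}
\kappa(s)\sum_{b=1}^l\frac{c_b}{t_b-s}=1
\end{equation}
has exactly $l$ solutions $s_1,\dots,s_l$. Indeed, there is one in each
interval $(t_b,t_{b+1})$ and one below $t_1$, the latter being positive in
the multiplicative case, and clearing denominators gives an equation of
degree $l$. Put
\[
f_{t,c}(s)=\prod_{j=1}^l(s-s_j).
\]
Thus $f_{t,c}$ is the monic multiple of
$\det(\diag(t_b)-s-\kappa(s)(\sqrt{c_bc_{b'}}))$. If the $t_b$ and $c_b$ are
rational, it has rational coefficients and can be computed in polynomial
time.

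\begin{lem}
\label{lem_secular}
Let $T=\sum_bt_bQ_b$ be the spectral decomposition of a point of a tracial
algebra $M$, and let $E\neq0$ be a projection. The following are equivalent:

1) $EQ_bE=c_bE$ for all $b$;

2) for every $j$, the spectral projection of $\delta(Z,T)$ at $s_j$ has trace
at least $\tau(E)$.

\noindent
If they hold, the spectral measure of $\delta(Z,T)$ has mass $\tau(E)$ at
each $s_j$, mass $\tau(Q_b)-\tau(E)$ at each $t_b$, and no other mass.
\end{lem}

\pf Assume 1). The elements $V_b=c_b^{-1/2}Q_bE$ are partial isometries with
initial projection $E$ and mutually orthogonal ranges, and
$E=\sum_b\sqrt{c_b}\,V_b$. The projection $F=\sum_bV_bV_b^*$ commutes with $T$
and dominates $E$. The $V_b$ identify $FMF$ with $M_l(EME)$, and there $T$
and $E$ become the scalar matrices $\diag(t_b)$ and $(\sqrt{c_bc_{b'}})$. So
on $F$ the eigenvalues of $\delta(Z,T)$ are the $s_j$, each with trace
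$\tau(E)$. On $1-F$ we have $\delta(Z,T)=T$. This proves 2) and the last
assertion.

Assume 2). Fix $s=s_j$, and let $\Pi$ be the kernel projection of
(\ref{eq_pencil}), so that $\tau(\Pi)\geq\tau(E)$. We have
\[
\Pi=\kappa(s)(T-s)^{-1}E\Pi .
\]
Hence the right support of $E\Pi$ is $\Pi$. Its left support is then a
subprojection of $E$ of trace $\tau(\Pi)$, so it equals $E$. Multiplying the
last display by $E$ gives
\[
\bigl(E-\kappa(s)E(T-s)^{-1}E\bigr)E\Pi=0,
\]
and so the first factor vanishes. Comparing with (\ref{eq_secular}), we get
\[
\sum_{b=1}^l\frac{EQ_bE-c_bE}{t_b-s_j}=0,\qquad j=1,\dots,l .
\]
The Cauchy matrix $\bigl(1/(t_b-s_j)\bigr)$ is invertible, which gives 1).
\qed

\subsection{The datum}

Set
\[
x_a=(k+1)^a\quad(1\leq a\leq m),\qquad y_b=b\quad(1\leq b\leq k),\qquad n=3m .
\]
Let $\omega_{ab}=y_b-x_a$ in the additive case and $\omega_{ab}=y_b/x_a$ in
the multiplicative case. Our choice of $x_a$ and $y_b$ ensures that
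\begin{equation}
\label{eq_order}
\omega_{ab}>\omega_{a'b'}\qquad\mbox{for all } b,b' \mbox{ whenever } a<a'.
\end{equation}
Let $\chi_Z(s)$ be $s^{n-3}(s-1)^3$ in the additive case and
$(s-1)^{n-3}(s-2)^3$ in the multiplicative case. Define the rest of $\Lambda$
by
\begin{align*}
\chi_X(s)&=\prod_a(s-x_a)^3, &
\chi_{ZX}(s)&=f_{x,v}(s)^3,\\
\chi_Y(s)&=\prod_b(s-y_b)^{3m_b}, &
\chi_{ZY}(s)&=f_{y,w}(s)^3\prod_b(s-y_b)^{3m_b-3},\\
\chi_{XY}(s)&=\prod_a(s-\omega_{a,h(a)})(s-\omega_{a,t(a)})^2 .
\end{align*}
The exponents are non-negative integers, and each polynomial has degree $n$.
The whole construction takes polynomial time.

To a flow $(p_a)$ in $N'$ we attach the following elements of $M_m(N')$:
\begin{equation}
\label{eq_model}
X=\diag(x_a),\qquad
Y=\diag\bigl(y_{h(a)}p_a+y_{t(a)}(1-p_a)\bigr),\qquad
E=\bigl(\sqrt{v_av_{a'}}\bigr).
\end{equation}
Here $E$ is a projection of trace $1/m$, and it determines $Z$ as above.

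\begin{lem}
\label{lem_model}
The triple $(X,Y,Z)$ given by (\ref{eq_model}) is a $\Lambda$--tetrahedron.
\end{lem}

\pf The types of $X$, $Y$, $Z$ and $\delta(X,Y)$ can be read off from
(\ref{eq_model}) and (\ref{eq_wm}). Let $P_a$ and $Q_b$ be the spectral
projections of $X$ and $Y$. Then $EP_aE=v_aE$. Also $EQ_bE$ is the product of
$E$ with the left side of (\ref{eq_flow}), so $EQ_bE=w_bE$. Lemma
\ref{lem_secular} gives the types of $\delta(Z,X)$ and $\delta(Z,Y)$. \qed

\subsection{The face that contains $X$ and $Y$}

The next lemma is an equality case of the classical rearrangement inequality
for traces.

\begin{lem}
\label{lem_commute}
Let $X=\sum_ax_aP_a$ and $Y=\sum_by_bQ_b$ be points of a tracial algebra such
that $X$, $Y$ and $\delta(X,Y)$ have types $\chi_X$, $\chi_Y$ and
$\chi_{XY}$. Then $X$ and $Y$ commute, and
\[
P_a=P_aQ_{h(a)}+P_aQ_{t(a)},\qquad \tau(P_aQ_{h(a)})=\frac1{3m}.
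\]
\end{lem}

\pf Put $W=\delta(X,Y)$. Let $P'_a$ be the sum of the spectral projections of
$W$ at $\omega_{a,h(a)}$ and $\omega_{a,t(a)}$. By (\ref{eq_order}) the
$P'_a$ are mutually orthogonal, and each has trace $1/m$. Put
$X'=\sum_ax_aP'_a$. Let $Y'=X'+W$ in the additive case and $Y'=X'W$ in the
multiplicative case. The pair $(X',Y')$ satisfies the conclusion of the
lemma, and $X'$, $Y'$ have types $\chi_X$, $\chi_Y$. It is enough to prove
that $X=X'$, for then also $Y=Y'$.

In the additive case we have $2\tau(XW)=\tau(Y^2)-\tau(X^2)-\tau(W^2)$. In
the multiplicative case we have $\tau(XW)=\tau(Y)$. The same identities hold
for $X'$ and $Y'$, so in both cases
\begin{equation}
\label{eq_trace}
\tau(XW)=\tau(X'W).
\end{equation}
For $2\leq c\leq m$ set $F_c=\sum_{a\geq c}P_a$ and $F'_c=\sum_{a\geq c}P'_a$.
By (\ref{eq_order}), $F'_c$ is the spectral projection of $W$ for an interval
$(-\infty,\theta_c)$, with $\theta_c$ outside the spectrum of $W$. The
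element $H_c=|W-\theta_c|$ is positive and invertible, and it commutes with
$F'_c$. Since $\tau(F_c)=\tau(F'_c)$,
\begin{align*}
\tau\bigl((F_c-F'_c)W\bigr)&=\tau\bigl((F_c-F'_c)(W-\theta_c)\bigr)\\
&=\tau\bigl((1-F'_c)F_c(1-F'_c)H_c\bigr)+\tau\bigl(F'_c(1-F_c)F'_cH_c\bigr).
\end{align*}
Both terms are non-negative, and they both vanish only if $F_c=F'_c$. Now
\[
X-X'=\sum_{c=2}^m(x_c-x_{c-1})(F_c-F'_c)
\]
has positive coefficients. So (\ref{eq_trace}) forces $F_c=F'_c$ for all $c$.
\qed

\subsection{End of the proof}

\noindent{\bf Proof of Theorem \ref{thm_main}.}
Given a representation $\rho$ in $N$, take its standard solution in $M_3(N)$,
the flow of Lemma \ref{lem_flow}, and the triple (\ref{eq_model}) in
$M_m(M_3(N))=M_n(N)$. This triple is $\bT(\rho)$. Part 1) is Lemma
\ref{lem_model}.

For 2), let $(X,Y,Z)$ be a $\Lambda$--tetrahedron in $M$, and let $P_a$ and
$Q_b$ be the spectral projections of $X$ and $Y$. By its type, $Z$ comes from
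a projection $E$ of trace $1/m$. Every root of $f_{x,v}$ has mass $1/m$ in
the spectral measure of $\delta(Z,X)$, and every root of $f_{y,w}$ has mass
$1/m$ in that of $\delta(Z,Y)$. Lemma \ref{lem_secular} gives
\begin{equation}
\label{eq_compress}
EP_aE=v_aE,\qquad EQ_bE=w_bE .
\end{equation}
Hence $U_a=v_a^{-1/2}P_aE$ satisfies $U_a^*U_a=E$ and $U_aU_a^*\leq P_a$. As
$\tau(P_a)=\tau(E)$, we have $U_aU_a^*=P_a$. Thus
$x\mapsto(U_a^*xU_{a'})_{a,a'}$ is a trace-preserving $*$--isomorphism
\[
M\cong M_m(N'),\qquad N'=EME .
\]
It takes $X$ to $\diag(x_a)$ and $E$ to $(\sqrt{v_av_{a'}})$. By Lemma
\ref{lem_commute}, the elements $p_a=U_a^*Q_{h(a)}U_a$ are projections of
trace $\frac13$ in $N'$, and $Y$ has the form (\ref{eq_model}). Since $Q_b$
commutes with every $P_a$,
\[
EQ_bE=\sum_av_aU_a^*Q_bU_a=\sum_{h(a)=b}v_ap_a+\sum_{t(a)=b}v_a(E-p_a).
\]
So the second equation in (\ref{eq_compress}) says that $(p_a)$ is a flow in
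$N'$. Lemmas \ref{lem_flow} and \ref{lem_frame} now identify $N'$ with
$M_3(e_1N'e_1)$ and the flow with that of a representation of $\cA$. This
proves 2), with $e=e_1$.

For 3), note that $\bT$ is continuous and commutes with unitary conjugation,
so it induces a continuous map $\Rep_d(\cA)\to\cM_d(\Lambda)$. In
$M_{nd}(\F)$ the projection $e$ has rank $d$, and the isomorphism in 2) is a
unitary change of basis. Hence the map is surjective.

Suppose that a unitary $U$ conjugates $\bT(\rho)$ to $\bT(\rho')$. It
commutes with $X$, so it is block diagonal in $M_m(M_{3d}(\F))$. It commutes
with $E$, all of whose entries are non-zero scalars, so its blocks are equal.
The common block conjugates one flow to the other. In particular it commutes
with the $e_i$ and the $p_0^{ij}$, so it is $\diag(U_0,U_0,U_0)$ for a
unitary $U_0\in M_d(\F)$. This $U_0$ conjugates $\rho$ to $\rho'$. The map is
therefore a continuous bijection between compact Hausdorff spaces. \qed

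\section{Appendix: the Ji--Natarajan--Vidick--Wright--Yuen theorem}
\label{sec_appendix}

The result of \cite{JNVWY} is stated in terms of games, so we include the
standard translation. A {\it game} has finite sets of questions $x$ and $y$
for two players, finite sets of answers, a probability distribution on pairs
of questions, and a rule declaring each quadruple $(x,y,a,b)$ winning or
losing. A {\it projective strategy} consists of a unit vector $\psi$ in
$H\otimes H$, with $H$ a finite-dimensional Hilbert space, and of families of
projections $A^x_a$ and $B^y_b$ on $H$ with $\sum_aA^x_a=\sum_bB^y_b=1$. On
questions $(x,y)$ it gives the answers $(a,b)$ with probability
$\langle\psi,(A^x_a\otimes B^y_b)\psi\rangle$. It is {\it consistent} if
$(P\otimes1)\psi=(1\otimes P)\psi$ for each of its projections $P$.

It is proved in \cite[\S12]{JNVWY} that one can compute from a Turing machine
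$T$ a game with the following properties. If $T$ halts, some consistent
projective strategy wins with probability $1$. If $T$ does not halt, no
strategy wins with probability greater than $\frac12$.

\begin{thm}[Ji--Natarajan--Vidick--Wright--Yuen]
\label{thm_games}
One can compute from a Turing machine $T$ a unitary presentation $\cA_T$ such
that:

1) if $T$ halts, then $\cA_T$ has a representation in a complex matrix
algebra;

2) if $T$ does not halt, then $\cA_T$ has no representation in a tracial
ultraproduct of complex matrix algebras.
\end{thm}

\pf Consider projections $A^x_a$ and $B^y_b$ with
$\sum_aA^x_a=\sum_bB^y_b=1$, and with $A^x_aB^y_b=0$ for every losing
quadruple whose questions have positive probability. Writing each projection
as $\frac12(1-u)$ with $u^2=1$ gives a unitary presentation $\cA_T$.

If $T$ halts, take a consistent strategy that always wins. By consistency,
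$\tau(c)=\langle\psi,(c\otimes1)\psi\rangle$ is a tracial state on the
algebra generated by its projections, and $\tau(A^x_aB^y_b)$ is the
probability of the answers $(a,b)$. This is also the squared $L^2$--norm of
$A^x_aB^y_b$. So the relations hold in the GNS representation of $\tau$,
which is finite-dimensional.

Conversely, take a representation in an ultraproduct, and lift each partition
of unity to a sequence of partitions of unity by matrix projections. Let
$\psi$ be the maximally entangled vector, and let the second player use the
transposed projections. The answers $(a,b)$ then have probability
$\tau(A^x_aB^y_b)$. The winning probability tends to $1$ along the
ultrafilter, so $T$ halts. \qed

\begin{cor}
\label{cor_gap}
Some $\cA_T$ has a representation in a tracial von Neumann algebra but none
in a tracial ultraproduct of complex matrix algebras.
\end{cor}

\pf Consider the complex $*$--algebra presented by $\cA_T$. Let $\Sigma$ be
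the cone of its self-adjoint elements that are sums of Hermitian squares and
commutators. Since the generators are unitary, $1$ is an order unit for
$\Sigma$. By the Hahn--Banach theorem, either $-1\in\Sigma$ or there is a
tracial state, and not both. A tracial state exists exactly when $\cA_T$ has
a representation in a tracial von Neumann algebra.

For each bound on the degrees and the number of terms, Tarski's theorem
decides whether $-1$ has such an expression modulo the relations. So the set
of $T$ for which $\cA_T$ has no representation in a tracial von Neumann
algebra is recursively enumerable. By Theorem \ref{thm_games} it consists of
non-halting machines. The set of all non-halting machines is not recursively
enumerable, so some non-halting $T$ lies outside it. \qed

\begin{thebibliography}{A-B-G-L}

\bibitem[A-A-M]{AAM}
Abrahamsen, M., Adamaszek, A., and Miltzow, T., The art gallery problem is
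$\exists\R$--complete, {\em J. ACM} {\bf 69} (2022), Article 4.

\bibitem[A-B-G-L]{ABGL}
Alekseev, A., Berenstein, A., Gurenkova, A., and Li, Y., Multiple Horn
problems for planar networks and invertible matrices, preprint, 2025.

\bibitem[A-C-F]{ACF}
Alekseev, A., Christandl, M., and Fraser, T., The tetrahedral Horn problem
and asymptotics of $U(n)$ $6j$ symbols, preprint, 2025.

\bibitem[A-M-W]{AMW}
Alekseev, A., Meinrenken, E., and Woodward, C., Linearization of Poisson
actions and singular values of matrix products, {\em Ann. Inst. Fourier}
{\bf 51} (2001), 1691--1717.

\bibitem[B+]{BCDLT}
Bercovici, H., Collins, B., Dykema, K., Li, W. S., and Timotin, D.,
Intersections of Schubert varieties and eigenvalue inequalities in an
arbitrary finite factor, {\em J. Funct. Anal.} {\bf 258} (2010), 1579--1627.

\bibitem[B-H]{BH}
Bridson, M., and Haefliger, A., {\em Metric spaces of non-positive
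curvature}, Springer, 1999.

\bibitem[C-S-W]{CSW}
Christandl, M., \c{S}ahino\u{g}lu, M. B., and Walter, M., Recoupling
coefficients and quantum entropies, {\em Ann. Henri Poincar\'e} {\bf 19}
(2018), 385--410.

\bibitem[C-D]{CD}
Collins, B., and Dykema, K., A linearization of Connes' embedding problem,
{\em New York J. Math.} {\bf 14} (2008), 617--641.

\bibitem[D]{Di}
Diestel, R., {\em Graph theory}, 5th edition, Springer, 2017.

\bibitem[E-L]{EL}
Evens, S., and Lu, J.-H., Thompson's conjecture for real semi-simple Lie
groups, in {\em The breadth of symplectic and Poisson geometry}, Progr. Math.
{\bf 232}, Birkh\"auser, 2005.

\bibitem[F]{Fr}
Fritz, T., Quantum logic is undecidable, {\em Arch. Math. Logic} {\bf 60}
(2021), 329--341.

\bibitem[J+]{JNVWY}
Ji, Z., Natarajan, A., Vidick, T., Wright, J., and Yuen, H.,
${\rm MIP}^*={\rm RE}$, arXiv:2001.04383.

\bibitem[K-L-M]{KLM}
Kapovich, M., Leeb, B., and Millson, J., Convex functions on symmetric
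spaces, side lengths of polygons and the stability inequalities for weighted
configurations at infinity, {\em J. Diff. Geom.} {\bf 81} (2009), 297--354.

\bibitem[K-M]{KM}
Kapovich, M., and Millson, J., Universality theorems for configuration spaces
of planar linkages, {\em Topology} {\bf 41} (2002), 1051--1107.

\bibitem[Kl1]{Kl1}
Klyachko, A., Stable bundles, representation theory and Hermitian operators,
{\em Selecta Math.} {\bf 4} (1998), 419--445.

\bibitem[Kl2]{Kl2}
Klyachko, A., Random walks on symmetric spaces and inequalities for matrix
spectra, {\em Linear Algebra Appl.} {\bf 319} (2000), 37--59.

\bibitem[K-T]{KT}
Knutson, A., and Tao, T., The honeycomb model of $GL_n(\C)$ tensor products
I: proof of the saturation conjecture, {\em J. Amer. Math. Soc.} {\bf 12}
(1999), 1055--1090.

\bibitem[O-S]{OS}
Ostrovskyi, V., and Samo\u{\i}lenko, Yu., {\em Introduction to the theory of
representations of finitely presented $*$--algebras I}, Harwood, 1999.

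\end{thebibliography}
\end{document}
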